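\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, tikz-cd, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Tikuisis-White-Winter Theorem with linear bounds]{The Tikuisis-White-Winter Theorem with linear bounds and outside the UCT class}
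\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Tikuisis, White, and Winter, as extended by Gabe, faithful amenable traces on separable, exact C$^*$-algebras in the UCT class are quasidiagonal. We prove a sharp quantitative form of this theorem in which no trace appears. If a completely positive, contractive map into matrices is nearly multiplicative up to errors of rank $r$, and non-zero elements have images of rank large compared with $r$, then a perturbation of rank $O(r)$ makes the map nearly multiplicative in operator norm. The linear bound is optimal. We also remove the UCT assumption for reduced crossed products by exact groups, where it is needed only over finite subgroups. For twisted \'etale groupoids which are amenable at infinity, we remove both the UCT and faithfulness. These algebras need not be KK-equivalent to nuclear ones.
\end{abstract}
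\maketitle

\section{Introduction}

The failure of a map from a C$^*$-algebra into matrices to be multiplicative can be measured in the operator norm or in the normalized Hilbert--Schmidt norm. Approximations of the second kind are supplied in abundance by von Neumann algebra theory, while those of the first kind are subject to topological obstructions. N.~Brown organized the comparison around the following notions in \cite{Brown}. Throughout, a trace is a tracial state, and c.p.c.\ stands for completely positive and contractive.

\begin{definition}
A trace $\tau$ on a separable C$^*$-algebra $A$ is \emph{amenable} if there are c.p.c.\ maps $\varphi_n : A \to \M_{k_n}$ such that, for all $a,b \in A$,
\[ \tr(\varphi_n(a)) \to \tau(a) \quad\text{and}\quad \|\varphi_n(ab) - \varphi_n(a)\varphi_n(b)\|_2 \to 0. \]
It is \emph{quasidiagonal} if this can be achieved with the operator norm in place of $\|\cdot\|_2$. The algebra $A$ is \emph{quasidiagonal} if it has c.p.c.\ maps into matrix algebras which are asymptotically multiplicative and asymptotically isometric in operator norm.
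\end{definition}

Tikuisis, White, and Winter proved in \cite{TWW} that faithful traces on separable, nuclear C$^*$-algebras satisfying the Universal Coefficient Theorem (UCT) are quasidiagonal. Gabe extended this in \cite{GabeQD} to faithful amenable traces on exact C$^*$-algebras in the UCT class, and Schafhauser gave an extension-theoretic proof in \cite{Sch}. Under the same hypotheses, there are now also an embedding into a simple AF-algebra \cite{SchAF} and a uniqueness theorem for the approximations \cite{HuaWhite}. Without exactness, amenable traces need not be quasidiagonal, by an example of Ozawa \cite{Ozawa}. A recent preprint of Lin \cite{Lin} announces that the UCT is unnecessary for unital, simple, nuclear C$^*$-algebras; we make no use of that work.

We strengthen the theorem of \cite{TWW, GabeQD, Sch} in two directions. The first concerns how much a given approximation must be changed. For a matrix $x$ and $\eps > 0$, put
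\[ \rk_\eps(x) = \min\{\rank(y) : \|x-y\| \leq \eps\}, \]
which is the number of singular values of $x$ exceeding $\eps$. A map $\psi$ is \emph{$(\cF,\eps)$-multiplicative} if $\|\psi(ab) - \psi(a)\psi(b)\| \leq \eps$ for all $a,b \in \cF$.

\begin{theorem}\label{thm:linear}
Let $A$ be a separable, exact C*-algebra satisfying the UCT. For every finite $\cF \subseteq A$ and $\eps > 0$, there are a finite set $\cG \subseteq A \setminus \{0\}$, a number $\delta > 0$, and an integer $C \geq 1$ with the following property. Suppose that $\varphi : A \to \M_k$ is c.p.c., $r \geq 0$ is an integer, and
\begin{enumerate}
\item $\rk_\delta(\varphi(ab) - \varphi(a)\varphi(b)) \leq r$ for all $a,b \in \cG$,
\item $\rk_{\|a\|/2}(\varphi(a)) \geq Cr$ for all $a \in \cG$.
\end{enumerate}
Then there are $m \leq Cr$ and an $(\cF,\eps)$-multiplicative c.p.c.\ map $\psi : A \to \M_{k+m}$ such that
\[ \rk_\eps\big(\psi(a) - (\varphi(a) \oplus 0_m)\big) \leq Cr \qquad (a \in \cF). \]
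\end{theorem}

For the approximations of a faithful amenable trace, (1) holds with $r = o(k)$, and the ranks in (2) are proportional to $k$. A perturbation of rank $o(k)$ does not affect the limiting trace, so Theorem~\ref{thm:linear} contains the theorem of \cite{TWW, GabeQD, Sch}. That theorem produces corrections of rank $o(k)$, whereas here the bound is independent of $k$. It is optimal up to the value of $C$ (Remark~\ref{rem:sharp}). Moreover, the ranks in (2) are compared only with the defect, and not with $k$. The faithful amenable trace can therefore be replaced by a condition which is also necessary for quasidiagonality.

\begin{corollary}\label{cor:qd}
A separable, exact C*-algebra $A$ satisfying the UCT is quasidiagonal if, and only if, for every finite $\cG \subseteq A \setminus \{0\}$ and $\delta > 0$ there is a c.p.c.\ map $\varphi$ from $A$ to a matrix algebra with
\[ \rk_\delta(\varphi(ab) - \varphi(a)\varphi(b)) < \delta \, \rk_{\|c\|/2}(\varphi(c)) \qquad (a,b,c \in \cG). \]
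When $A$ is quasidiagonal, Theorem~\ref{thm:linear} holds with hypothesis \textup{(2)} deleted.
\end{corollary}

For instance, let $\Gamma$ be a countable amenable group. Given $\cF \subseteq C^*(\Gamma)$ and $\eps$, there are a finite set $K \subseteq \Gamma$ and a constant $C$ such that, for \emph{every} finite $S \subseteq \Gamma$, the compression of the regular representation to $\ell^2(S)$ can be made $(\cF,\eps)$-multiplicative at a cost of rank $C|KS \setminus S|$.

The second direction concerns the UCT.

\begin{theorem}\label{thm:crossed}
Let a countable exact group $\Gamma$ act on a separable, exact C*-algebra $B$, and suppose that $B \rtimes H$ satisfies the UCT for each finite subgroup $H \leq \Gamma$. If $A$ is stably isomorphic to $B \rtimes_r \Gamma$, then every faithful amenable trace on $A$ is quasidiagonal.
\end{theorem}

Gabe's theorem is the case of the trivial group. No form of the Baum--Connes conjecture is assumed for $\Gamma$, and $A$ need not satisfy the UCT or even be KK-equivalent to a nuclear C$^*$-algebra (Example~\ref{ex:nonUCT}). For commutative coefficients, groups can be replaced by groupoids, and faithfulness can be dropped too.

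\begin{theorem}\label{thm:groupoid}
Let $\Sigma$ be a twist over a second countable, locally compact, Hausdorff \'etale groupoid $G$ which is amenable at infinity. Every amenable trace on $C^*_r(G,\Sigma)$ is quasidiagonal. If $C^*_r(G,\Sigma)$ has a faithful amenable trace, then it embeds into a unital, simple AF-algebra.
\end{theorem}

These results fall short of showing that every amenable trace on every exact C$^*$-algebra is quasidiagonal. We have not been able to prove or refute that statement.

Here is the strategy. In \cite{Sch}, *-homomorphisms are lifted modulo the trace-kernel ideal. We work modulo much smaller ideals. Fix a free ultrafilter $\omega$ on $\mathbb N$ and positive integers $k_n$ and $s_n$ with $s_n \to \infty$. In the norm ultraproduct $\cM = \prod_\omega \M_{k_n}$, consider the \emph{rank ideal}
\begin{equation}\label{eqn:Js}
J_s = \Big\{ (x_n)_n \in \cM : \lim_{n \to \omega} \rk_\eps(x_n)/s_n < \infty \text{ for all } \eps > 0 \Big\},
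\end{equation}
and let $q : \cM \to \cM/J_s$ be the quotient map. Theorems~\ref{thm:linear} and~\ref{thm:crossed} both come from the following lifting result.

\begin{theorem}\label{thm:lifting}
Let $\theta : A \to D$ be a *-homomorphism between separable C*-algebras, where $A$ is exact and $D$ satisfies the UCT. Let $\varphi : D \to \cM/J_s$ be a nuclear *-homomorphism. If $\varphi \circ \theta$ is injective and its range does not contain $1$, then there is a nuclear *-homomorphism $\psi : A \to \cM$ with $q \circ \psi = \varphi \circ \theta$.
\end{theorem}

The proof follows the plan of \cite{Sch}: an extension is shown to be both absorbing and stably trivial. Three points are different. The quotient $\cM/J_s$ is not simple, so fullness is unavailable, and absorption comes instead from the total ordering of ranks. The group $K_0(J_s)$ is not divisible, so we split the relevant extension of $K_0$-groups by hand. Finally, injectivity is used only on $A$, and the UCT only on $D$. A similar transfer of the lifting problem between algebras, along homotopies, appears in Neagu's work \cite{Neagu}. For Theorems~\ref{thm:crossed} and~\ref{thm:groupoid}, we extend the trace to an algebra in the UCT class. This combines Higson's use of spaces of probability measures \cite{Higson} with a version of Zimmer's fixed point property \cite{Zimmer}.

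Section~\ref{sec:splitting} contains an abstract splitting result. Its hypotheses are checked for the rank ideals in Section~\ref{sec:ideals}, and the reduction to separable algebras in Section~\ref{sec:separable} completes the proof of Theorem~\ref{thm:lifting}. Section~\ref{sec:linear} proves Theorem~\ref{thm:linear} and its corollary, and Section~\ref{sec:UCT} proves Theorems~\ref{thm:crossed} and~\ref{thm:groupoid}.

\section{A Relative Splitting Result}\label{sec:splitting}

We use the terminology for extensions from \cite[Section 2]{Sch}. Let $I$ be separable and stable. A map $\sigma$ into $M(I)$ is \emph{weakly nuclear} if $x\sigma(\cdot)x^*$ is nuclear for all $x \in I$. Call an extension by $I$ \emph{nuclearly trivial} if its Busby invariant lifts to a weakly nuclear *-homomorphism. An extension $\eta$ is \emph{nuclearly absorbing} if it is strongly unitarily equivalent to $\eta \oplus \eta'$ for every nuclearly trivial $\eta'$. An extension with middle algebra $E$ is \emph{purely large} if, for each $y \in E \setminus I$, the algebra $\overline{yIy^*}$ contains a stable subalgebra which is full in $I$.

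We need the following known results, in which all algebras are separable.
\begin{itemize}
\item[(E1)] An extension by a stable ideal is nuclearly absorbing if its forced unitization is purely large (\cite[Theorem 6]{EK}; see \cite[Section 2]{GabeAbs} for the non-unital formulation).
\item[(E2)] Let $D$ satisfy the UCT, and let $\eta$ be an extension of $D$ by a stable ideal with a weakly nuclear c.p.c.\ splitting. If both boundary maps of $\eta$ vanish and both resulting extensions of $K$-groups split, then there is a nuclearly trivial $\eta'$ such that $\eta \oplus \eta'$ is nuclearly trivial. This is the UCT together with Skandalis's isomorphism $\Ext_{\mathrm{nuc}}(D,I) \cong \Ext^{-1}(D,I)$; see \cite{Skandalis} and \cite[Section 2]{Sch}.
\item[(E3)] A C$^*$-algebra $H$ with real rank zero and cancellation of projections is stable if every projection in $H \otimes \cK$ is equivalent to one in $H$ (\cite[Proposition 3.4]{Rordam}).
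\item[(E4)] Let $I$ be an ideal in $E$, let $A$ be exact, and let $\psi : A \to E$ be a *-homomorphism. If the induced map $A \to E/I$ is nuclear and the induced map $A \to M(I)$ is weakly nuclear, then $\psi$ is nuclear. This is shown in the first half of the proof of \cite[Theorem 1.4]{Sch}.
\end{itemize}
Cuntz subequivalence is denoted by $\precsim$.

\begin{proposition}\label{prop:splitting}
Let $E$ be a separable, unital C*-algebra with a proper ideal $I$, and let $q : E \to Q = E/I$ be the quotient map. Let $\theta : A \to D$ and $\varphi : D \to Q$ be *-homomorphisms, where $A$ is separable and exact, and $D$ is separable and satisfies the UCT. Assume that
\begin{enumerate}
\item[(a)] $I$ has real rank zero and stable rank one, and $K_1(I) = K_1(Q) = 0$;
\item[(b)] $p \precsim x$ in $E$ whenever $p \in \M_\infty(I)$ is a projection and $x \in E_+ \setminus I$;
\item[(c)] $\varphi$ has a nuclear c.p.c.\ lift $D \to E$;
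\item[(d)] $K_0(\varphi)$ lifts to a homomorphism $K_0(D) \to K_0(E)$.
\end{enumerate}
If $\varphi \circ \theta$ is injective and its range does not contain $1$, then it lifts to a nuclear *-homomorphism $A \to E$.
\end{proposition}

\begin{proof}
We may assume $I \neq 0$. Fix $y \in E \setminus I$, and put $x = yy^*$ and $H = \overline{yIy^*} = \overline{xEx} \cap I$. By (b), every projection in $\M_\infty(I)$ is equivalent to a projection in $\overline{xEx}$, and the latter lies in $H$. Since $I$ has real rank zero, $H$ is full in $I$. Also, $H$ inherits real rank zero and cancellation from $I$, so it is stable by (E3). The case $y = 1$ shows that $I$ is stable.

Let $\eta : 0 \to I \to E_D \to D \to 0$ be the pullback along $\varphi$ of the extension $0 \to I \to E \to Q \to 0$, and let $\theta^*\eta$ be the pullback of $\eta$ along $\theta$. The hypotheses on $\varphi \circ \theta$ say that its unital extension to the forced unitization of $A$ is injective. The middle algebra of the unitization of $\theta^*\eta$ is thus the subalgebra $q^{-1}(\varphi(\theta(A)) + \mathbb C 1)$ of $E$. By the first paragraph and (E1), $\theta^*\eta$ is nuclearly absorbing.

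Next we apply (E2) to $\eta$. Condition (c) provides a weakly nuclear c.p.c.\ splitting. By (a) and naturality, both boundary maps vanish, and there is a commuting diagram with exact rows
\[ \begin{tikzcd}
0 \arrow{r} & K_0(I) \arrow{r} \arrow[equals]{d} & K_0(E_D) \arrow{r} \arrow{d} & K_0(D) \arrow{r} \arrow{d}{K_0(\varphi)} & 0 \\
0 \arrow{r} & K_0(I) \arrow{r} & K_0(E) \arrow{r} & K_0(Q) \arrow{r} & 0.
\end{tikzcd} \]
The upper row is therefore the pullback of the lower row, and it splits by (d). The extension of $K_1$-groups splits because $K_1(I) = 0$. So there is a nuclearly trivial $\eta'$ for which $\eta \oplus \eta'$ is nuclearly trivial.

Nuclear triviality is preserved by pulling back along $\theta$. Hence $\theta^*\eta'$ and $\theta^*\eta \oplus \theta^*\eta'$ are nuclearly trivial, and by absorption, so is $\theta^*\eta$. This gives a *-homomorphism $\psi : A \to E$ which lifts $\varphi \circ \theta$ and is weakly nuclear as a map to $M(I)$. As $\varphi$ is nuclear by (c), $\psi$ is nuclear by (E4).
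\end{proof}

\section{The Rank Ideals}\label{sec:ideals}

For matrices $x$ and $y$, the definition of $\rk_\eps$ gives $\rk_\eps(x^*) = \rk_\eps(x)$ and
\begin{equation}\label{eqn:weyl}
\rk_{\eps + \eps'}(x+y) \leq \rk_\eps(x) + \rk_{\eps'}(y).
\end{equation}
Also, multiplying $x$ on either side by a contraction does not increase $\rk_\eps(x)$. It follows that the condition in \eqref{eqn:Js} does not depend on the representing sequence, and that $J_s$ is a closed ideal of $\cM$. We assume that $J_s$ is proper, which means that $k_n/s_n \to \infty$ along $\omega$. All estimates $O(\cdot)$ in this section are along $\omega$.

\begin{proposition}\label{prop:ideals}
\hfill
\begin{enumerate}
\item $J_s$ has real rank zero and stable rank one, and
\[ K_1(J_s) = K_1(\cM/J_s) = 0. \]
\item If $p \in \M_\infty(J_s)$ is a projection and $x \in \cM_+ \setminus J_s$, then $p \precsim x$.
\item The map $K_0(q) : K_0(\cM) \to K_0(\cM/J_s)$ has a homomorphic section.
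\end{enumerate}
\end{proposition}

\begin{proof}
(1) The finite von Neumann algebra $\prod_n \M_{k_n}$ has real rank zero, stable rank one, and trivial $K_1$-group. The first two properties pass to ideals and quotients. Stable rank one makes quotient maps surjective on $K_1$, so $K_1(\cM) = K_1(\cM/J_s) = 0$. Real rank zero allows projections to be lifted (see \cite{BrownPedersen}), so $K_0(q)$ is surjective. The six-term sequence now gives $K_1(J_s) = 0$.

(2) Represent $p$ by projections $p_n$ and $x$ by positive matrices $x_n$. Then $\rank(p_n) = O(s_n)$, whereas $\rk_\eps(x_n)/s_n \to \infty$ for some $\eps > 0$. For $\omega$-almost all $n$, the projection $p_n$ is thus subequivalent to the spectral projection of $x_n$ for $(\eps,\infty)$. So $p_n = v_n^* x_n v_n$ with $\|v_n\| \leq \eps^{-1/2}$.

(3) Taking ranks identifies $K_0(\cM)$ with the group of $m = (m_n)_n$ in the algebraic ultrapower of $\mathbb Z$ such that $m_n = O(k_n)$. The kernel of $K_0(q)$ is the image of $K_0(J_s)$, namely the subgroup $Z$ defined by $m_n = O(s_n)$.

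Let $V \subseteq K_0(\cM)$ consist of the elements divisible by every positive integer. Since $K_0(\cM)$ is torsion-free, $V$ is a vector space over $\mathbb Q$, and $V \cap Z$ is a subspace. We claim that $V + Z = K_0(\cM)$. Let $l_n$ be the largest integer with $l_n! \leq s_n$, so that $l_n \to \infty$. Given $m \in K_0(\cM)$, round $m_n$ down to a multiple $m'_n$ of $l_n!$. Then $m' \in V$ and $m - m' \in Z$, which proves the claim. Since $K_0(q)$ is surjective, it maps any linear complement of $V \cap Z$ in $V$ isomorphically onto $K_0(\cM/J_s)$.
\end{proof}

\section{A Separable Subextension}\label{sec:separable}

Call a family of separable, unital subalgebras of $\cM$ \emph{large} if every separable subalgebra is contained in a member, and the closed union of any increasing sequence of members is a member. Interleaving sequences shows that a finite intersection of large families is large. We will also use the standard fact that
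\begin{equation}\label{eqn:union}
\overline{\textstyle\bigcup_j E_j} \cap J_s = \overline{\textstyle\bigcup_j (E_j \cap J_s)}
\end{equation}
for an increasing sequence of subalgebras $E_j$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:lifting}}]
The hypotheses force $J_s$ to be proper. For a separable, unital subalgebra $E \subseteq \cM$, write $I = E \cap J_s$ and $Q = q(E)$. It is enough to show that each of the conditions (a)--(d) of Proposition~\ref{prop:splitting} holds for a large family of $E$, where (c) and (d) include the requirement $\varphi(D) \subseteq Q$.

The properties in (a) hold for $J_s$ and $\cM/J_s$ by Proposition~\ref{prop:ideals}(1), and they are separably inheritable \cite[II.8.5]{Blackadar}. Given $E_1$, choose a separable $I_1 \subseteq J_s$ which contains $E_1 \cap J_s$ and has the required properties. Choose also a separable $Q_1 \supseteq q(E_1)$ with $K_1(Q_1) = 0$. Let $E_2$ be generated by $E_1$, $I_1$, and lifts of a dense sequence in $Q_1$, and repeat. By \eqref{eqn:union}, the closed union of the $E_j$ satisfies (a). Condition (a) passes to increasing unions for the same reason.

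For (b), suppose $x \in E_+$ has distance $d > 0$ from $J_s$. If $x' \in E_+$ satisfies $\|x - x'\| < d/3$, and $d/3 < t < d/2$, then
\[ (x'-t)_+ \precsim x \text{ in } E \quad\text{and}\quad (x'-t)_+ \notin J_s. \]
It therefore suffices to test (b) on the elements $(x'-t)_+$ outside $J_s$, with $t$ rational and $x'$ in a dense subset of $E_+$. Likewise, it suffices to test one projection from each of the countably many equivalence classes over $I$. With \eqref{eqn:union}, this shows that (b) passes to increasing unions. Given $E_1$, Proposition~\ref{prop:ideals}(2) lets us adjoin elements implementing these countably many comparisons. Iterating and taking the closed union gives an algebra satisfying (b).

Conditions (c) and (d) pass to larger algebras, so we need only find one $E$ for which they hold. By the Choi--Effros theorem \cite{ChoiEffros}, $\varphi$ has a nuclear c.p.c.\ lift to $\cM$. Condition (c) holds once $E$ contains the ranges of a sequence of matricial approximations of this lift. By Proposition~\ref{prop:ideals}(3), there is a homomorphism $\lambda : K_0(D) \to K_0(\cM)$ with $K_0(q) \circ \lambda = K_0(\varphi)$. The groups $K_0(\cM)$ and $K_0(\cM/J_s)$ are the direct limits of the groups $K_0(E)$ and $K_0(q(E))$, and any countably many $E$ have a common upper bound. Since $K_0(D)$ is countable, $\lambda$ factors through some $K_0(E)$. After one further enlargement, the lifting identity holds in $K_0(q(E))$. This gives (d), and Proposition~\ref{prop:splitting} applies.
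\end{proof}

\section{The Proofs of Theorem \ref{thm:linear} and Corollary \ref{cor:qd}}\label{sec:linear}

Recall that a c.p.c.\ map from an exact C$^*$-algebra into an injective von Neumann algebra, such as $\prod_n \M_{k_n}$, is nuclear. Indeed, it is nuclear as a map into $B(\mathcal H)$, and one composes with a conditional expectation. In the other direction, a nuclear c.p.c.\ map from a separable C$^*$-algebra into $\cM$ is induced by a sequence of c.p.c.\ maps, by the Choi--Effros theorem.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:linear}}]
Suppose that the statement fails for $(\cF,\eps)$. We may assume $0 \notin \cF$. Choose increasing finite sets $\cG_n \subseteq A \setminus \{0\}$ which contain $\cF$ and have dense union. For each $n$, let $\varphi_n : A \to \M_{k_n}$ and $r_n$ be a counterexample for $(\cG,\delta,C) = (\cG_n, 1/n, n)$. If $r_n = 0$ and $1/n \leq \eps$, then $\psi = \varphi_n$ would satisfy the conclusion. So we may assume $r_n \geq 1$ for all $n$. By (2), $k_n \geq n r_n$.

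Put $s_n = \lceil \sqrt n \, \rceil r_n$ and $\cM = \prod_\omega \M_{2k_n}$, and regard $\varphi_n$ as taking values in the upper left corner of $\M_{2k_n}$. By (1), the maps $\varphi_n$ induce a *-homomorphism $\varphi : A \to \cM/J_s$, which is nuclear as $A$ is exact. For $a \in \bigcup_n \cG_n$, hypothesis (2) gives
\[ \rk_{\|a\|/2}(\varphi_n(a))/s_n \to \infty, \]
and hence $\|\varphi(a)\| \geq \|a\|/2$ by \eqref{eqn:weyl}. By density, $\varphi$ is injective. The unit of the lower right corner is non-zero modulo $J_s$ and annihilates $\varphi(A)$, so $1 \notin \varphi(A)$. Theorem~\ref{thm:lifting}, with $D = A$, now yields c.p.c.\ maps $\psi_n : A \to \M_{2k_n}$ which induce a *-homomorphism $A \to \cM$ lifting $\varphi$.

Let $\cF' = \cF \cup \{ab : a,b \in \cF\}$, and choose $\gamma > 0$ with
\[ \gamma\big(3 + 4\max_{a \in \cF}\|a\|\big) \leq \eps. \]
There is a constant $C_0$ such that, for $\omega$-almost all $n$, the map $\psi_n$ is $(\cF,\gamma)$-multiplicative and
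\[ \psi_n(a) = \varphi_n(a) + y_{n,a} + z_{n,a}, \qquad \rank(y_{n,a}) \leq C_0 s_n, \quad \|z_{n,a}\| \leq \gamma \]
for all $a \in \cF'$. Let $e_n$ be the projection onto the span of $\mathbb C^{k_n} \oplus 0$ and the ranges of all $y_{n,a}$ and $y_{n,a}^*$. Its rank is at most $k_n + 2|\cF'|C_0 s_n$. The compression $\psi_n' = e_n \psi_n(\cdot) e_n$ satisfies
\[ \psi'_n(a) = \varphi_n(a) + y_{n,a} + e_n z_{n,a} e_n \qquad (a \in \cF'). \]
Thus $\psi'_n$ is within $2\gamma$ of $\psi_n$ on $\cF'$, and so it is $(\cF,\eps)$-multiplicative. Also $\rk_\eps(\psi'_n(a) - \varphi_n(a)) \leq C_0 s_n$ for $a \in \cF$. For large $n$, we have $2|\cF'|C_0 s_n \leq n r_n$, which contradicts the choice of $\varphi_n$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:qd}}]
If $A$ is quasidiagonal, there is a $(\cG,\delta)$-multiplicative c.p.c.\ map $\rho : A \to \M_d$ with $\|\rho(c)\| > \|c\|/2$ for all $c \in \cG$. For this map, the left side of the stated inequality is zero and the right side is positive.

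Conversely, suppose the condition holds. Given a finite $\cF \subseteq A \setminus \{0\}$ and $0 < \eps < \min_{a \in \cF}\|a\|/2$, take $\cG$, $\delta$, and $C$ from Theorem~\ref{thm:linear}. We may assume $\cF \subseteq \cG$ and $\delta \leq 1/C$. Choose $\varphi$ as in the condition, and let $r$ be the maximum of the left side. Then (1) holds, and (2) holds with strict inequality. By \eqref{eqn:weyl}, the resulting $(\cF,\eps)$-multiplicative map $\psi$ satisfies $\|\psi(a)\| > \|a\|/2 - \eps$ for $a \in \cF$. A sequence of such maps induces an injective, hence isometric, *-homomorphism into an ultraproduct of matrix algebras. So $A$ is quasidiagonal.

For the last assertion, take $\cG$, $\delta$, and $C$ from Theorem~\ref{thm:linear}, and let $\rho : A \to \M_d$ be as in the first paragraph. If $\varphi$ satisfies (1), then $\varphi \oplus \rho^{\oplus Cr}$ satisfies (1) and (2). Applying the theorem to this map gives the conclusion for $\varphi$, with constant $C(d+1)$.
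\end{proof}

\begin{remark}\label{rem:sharp}
For every non-zero quasidiagonal $A$, the linear bound is best possible. Fix $a \in A_+$ of norm one and a state $\chi$ with $\chi(a) = 1$. Let $\cF = \{a,a^2\}$ and $\eps < 1/16$. For any $\cG$, $\delta$, $C$, and $r \geq 1$, the map $\varphi = \rho^{\oplus Cr} \oplus \frac12\chi(\cdot)1_r$ satisfies (1) and (2), where $\rho$ is as above. The matrix $\varphi(a^2) - \varphi(a)^2$ has at least $r$ singular values equal to $1/4$. If $\psi$ is c.p.c.\ and $(\cF,\eps)$-multiplicative, with $\rk_\eps(\psi(b) - (\varphi(b) \oplus 0)) \leq r'$ for $b \in \cF$, then \eqref{eqn:weyl} gives $\rk_{4\eps}(\varphi(a^2) - \varphi(a)^2) \leq 3r'$. Hence $r' \geq r/3$.
\end{remark}

\section{The Proofs of Theorems \ref{thm:crossed} and \ref{thm:groupoid}}\label{sec:UCT}

We first record what Theorem~\ref{thm:lifting} says about traces. Note that $\sigma$ is not required to be faithful.

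\begin{proposition}\label{prop:relative}
Let $\theta : A \to D$ be a *-homomorphism between separable, exact C*-algebras, where $D$ satisfies the UCT. If $\sigma$ is an amenable trace on $D$ and $\tau = \sigma \circ \theta$ is a faithful trace on $A$, then $\tau$ is quasidiagonal.
\end{proposition}

\begin{proof}
Let $\varphi_n : D \to \M_{k_n}$ witness the amenability of $\sigma$, and let $\cG_n \subseteq D$ be increasing finite sets with dense union. Passing to a subsequence and amplifying, we may assume that $n^3$ divides $k_n$ and that $\|\varphi_n(ab) - \varphi_n(a)\varphi_n(b)\|_2 \leq n^{-2}$ for $a,b \in \cG_n$. Then
\[ \rk_{1/n}(\varphi_n(ab) - \varphi_n(a)\varphi_n(b)) \leq s_n := k_n/n^2 \qquad (a,b \in \cG_n). \]
Add to $\varphi_n$ a zero block of size $k_n/n$, and let $\cM$ be the ultraproduct of the enlarged matrix algebras. We obtain a nuclear *-homomorphism $\varphi : D \to \cM/J_s$ whose range does not contain $1$. The limit trace $\tr_\omega$ vanishes on $J_s$, and $\tr_\omega \circ \varphi \circ \theta = \tau$. In particular, $\varphi \circ \theta$ is injective. By Theorem~\ref{thm:lifting}, there is a nuclear *-homomorphism $\psi : A \to \cM$ with $\tr_\omega \circ \psi = \tau$. A subsequence of a c.p.c.\ lift of $\psi$ shows that $\tau$ is quasidiagonal.
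\end{proof}

Below we use that a trace on an exact C$^*$-algebra is amenable if, and only if, its GNS representation generates an injective von Neumann algebra \cite[Theorems 3.2.2 and 4.3.3]{Brown}.

\subsection*{Crossed products}
Since $\Gamma$ is exact, it acts amenably on a compact metrizable space $X$. The induced action on the space $P$ of probability measures on $X$ is amenable as well; see \cite{Higson} or \cite[Chapter 5]{BrownOzawa}. Write $B_P = B \otimes C(P)$, with the diagonal action. The next lemma is a known consequence of Tu's theorem.

\begin{lemma}\label{lem:UCT}
Under the hypotheses of Theorem~\ref{thm:crossed}, $B_P \rtimes_r \Gamma$ is exact and satisfies the UCT.
\end{lemma}

\begin{proof}
Exactness follows from that of $B$ and $\Gamma$. By \cite[Th\'eor\`eme 9.3]{Tu}, applied to the amenable groupoid $\Gamma \ltimes P$, the algebra $C(P)$ is a retract in $KK^\Gamma$ of a proper $\Gamma$-algebra. The same is then true of $B_P$. By \cite[Sections 7 and 9]{MeyerNest}, the reduced crossed product of such a retract satisfies the UCT provided that its crossed products by all finite subgroups do. A finite subgroup $H$ fixes a point of the convex set $P$, so $P$ is $H$-equivariantly contractible. Hence $B_P \rtimes H$ is homotopy equivalent to $B \rtimes H$, which satisfies the UCT.
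\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:crossed}}]
After replacing $B$ by $B \otimes \cK$, we may identify $B \rtimes_r \Gamma$ with $A \otimes \cK$. Let $\tau$ be a faithful amenable trace on $A$, let $N = \pi_\tau(A)''$, and let $\cN = N \,\bar\otimes\, B(\ell^2)$ with its semifinite trace $\Tr$. Both von Neumann algebras are injective. Let
\[ \pi : M(B \rtimes_r \Gamma) \to \cN \]
be the extension of $\pi_\tau \otimes \mathrm{id}$ to multipliers, let $u_g \in \cN$ be the images of the canonical unitaries, and put $L = \pi(B)''$.

The trace $\Tr \circ \pi$ is densely finite on $B \rtimes_r \Gamma$, so it is finite on $(b - t)_+$ for all $b \in B_+$ and $t > 0$. Since $\pi|_B$ is non-degenerate, $\Tr$ is semifinite on $L$. There is therefore a unique normal, trace-preserving conditional expectation $\mathbb E : \cN \to L$. By uniqueness, $\mathbb E$ commutes with each $\operatorname{Ad}(u_g)$. Being an $L$-bimodule map, it sends $L' \cap \cN$ into the center $Z(L)$.

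The inclusion of $B \rtimes_r \Gamma$ into $(B \otimes C(X)) \rtimes_r \Gamma$ is non-degenerate, so it extends to an inclusion of multiplier algebras. By injectivity, $\pi$ extends to a unital, completely positive map
\[ \Phi_0 : M((B \otimes C(X)) \rtimes_r \Gamma) \to \cN, \]
and $M(B \rtimes_r \Gamma)$ lies in its multiplicative domain. Thus, for $f \in C(X)$,
\[ \Phi_0(f) \in L' \cap \cN \quad\text{and}\quad \Phi_0(g \cdot f) = u_g \Phi_0(f) u_g^*. \]
So $\Phi = \mathbb E \circ \Phi_0 : C(X) \to Z(L)$ is unital, positive, and equivariant. The formula $\chi \mapsto \chi \circ \Phi$ defines a continuous, equivariant map from the spectrum of $Z(L)$ to $P$. Dually, we obtain a unital, equivariant *-homomorphism $\rho : C(P) \to Z(L)$.

The maps $\pi|_B$, $\rho$, and $u$ form a covariant representation of $B_P$. The full and reduced crossed products of $B_P$ coincide by amenability \cite[Theorem 4.3.4]{BrownOzawa}. So we get a *-homomorphism $\tilde\pi : B_P \rtimes_r \Gamma \to \cN$ which extends $\pi$ on $B \rtimes_r \Gamma$.

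Let $e = 1 \otimes e_{11} \in M(A \otimes \cK)$ and $D = e(B_P \rtimes_r \Gamma)e$. This is a full corner, so $D$ is exact and satisfies the UCT by Lemma~\ref{lem:UCT}. It contains $A = e(A \otimes \cK)e$, and $\tilde\pi$ restricts to a map $D \to N$ extending $\pi_\tau$. Composing with the trace of $N$ gives a trace $\sigma$ on $D$ which extends $\tau$. Its GNS von Neumann algebra is $N$, so $\sigma$ is amenable. Now apply Proposition~\ref{prop:relative}.
\end{proof}

\subsection*{Groupoids}
Write $X$ for the unit space of $G$, and $r$ and $s$ for its range and source maps. We say that $G$ is \emph{amenable at infinity} if it acts on a second countable, locally compact, Hausdorff space $Y$, with proper and surjective anchor map $p : Y \to X$, such that $G \ltimes Y$ is amenable (cf.\ \cite{AD}). This includes the groupoids of all partial actions of countable exact groups on second countable, locally compact spaces. We regard $\Sigma$ as a Fell line bundle, and use the same letter for its pullbacks. For an amenable twisted groupoid of the kind considered here, the full and reduced C$^*$-algebras agree \cite{SimsWilliams}, are nuclear \cite{Takeishi}, and satisfy the UCT \cite{BarlakLi}.

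Let $P$ be the set of probability measures on $Y$ which are concentrated on a single fiber of $p$, and let $\bar p : P \to X$ record that fiber. The set $P \cup \{0\}$ consists of the positive functionals $m$ on $C_0(Y)$ for which $h \mapsto m(h \circ p)$ is multiplicative on $C_0(X)$. It is therefore weak$^*$-compact and metrizable. So $P$ is locally compact and second countable, and $\bar p$ is continuous and proper.

For $f \in C_0(Y)$, define $\hat f \in C_0(P)$ by $\hat f(m) = m(f)$. If $V \subseteq X$ is open, the functions $\hat f$ with $f \in C_0(p^{-1}(V))$ generate $C_0(\bar p^{-1}(V))$, by the Stone--Weierstrass theorem. The groupoid $G$ acts on $P$ by pushing measures forward. For an open bisection $U$, write $\alpha_U$ for the induced isomorphism from functions over $s(U)$ to functions over $r(U)$, on either $Y$ or $P$. Then $\alpha_U(\hat f) = \widehat{\alpha_U(f)}$.

The groupoid $G \ltimes P$ is amenable. Indeed, let $\xi_i(y,g) \geq 0$, where $r(g) = p(y)$, be compactly supported, continuous functions forming an approximate invariant mean for $G \ltimes Y$. Since $p$ is proper, the functions $(m,g) \mapsto \int \xi_i(y,g)\,dm(y)$ form one for $G \ltimes P$.

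\begin{proof}[\textbf{Proof of Theorem \ref{thm:groupoid}}]
Put $A = C^*_r(G,\Sigma)$. Pulling back sections embeds $A$ into the nuclear algebra $C^*_r(G \ltimes Y,\Sigma)$, so $A$ is exact. Let $\tau$ be an amenable trace on $A$. Write $\pi = \pi_\tau$, $N = \pi(A)''$, and $L = \pi(C_0(X))''$, and let $\mathbb E : N \to L$ be the trace-preserving conditional expectation. Since $N$ is injective, $\pi$ extends to a c.p.c.\ map $\Phi_0 : C^*_r(G \ltimes Y,\Sigma) \to N$, which is an $A$-bimodule map.

Let $\Phi = \mathbb E \circ \Phi_0|_{C_0(Y)}$. Then $\Phi(h \circ p) = \pi(h)$ for $h \in C_0(X)$, so $\chi \circ \Phi \in P \cup \{0\}$ for every character $\chi$ of $L$. This yields a *-homomorphism $\rho : C_0(P) \to L$ with $\rho(\hat f) = \Phi(f)$, and in particular $\rho(h \circ \bar p) = \pi(h)$. We claim that
\begin{equation}\label{eqn:covariance}
\pi(a)\rho(F) = \rho(\alpha_U(F))\pi(a)
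\end{equation}
whenever $U$ is an open bisection, $a \in C_c(U,\Sigma)$, and $F \in C_0(\bar p^{-1}(s(U)))$.

It suffices to treat $F = \hat f$ with $f \in C_0(p^{-1}(s(U)))$. Put $v = \pi(a)$. From $af = \alpha_U(f)a$, we get $v\Phi_0(f) = \Phi_0(\alpha_U(f))v$. Since $vLv^*$ and $v^*Lv$ lie in $L$, pairing against $L$ with the trace shows that $\mathbb E(vxv^*) = v\mathbb E(x)v^*$ for all $x \in N$. Consequently $z = v\Phi(f) - \Phi(\alpha_U(f))v$ satisfies $zv^* = 0$. The support projection $e$ of $v^*v$ lies in the commutative algebra $L$, so $z = ze$. As $zv^*v = 0$ forces $ze = 0$, the claim follows.

Write $\ker\rho = C_0(P \setminus W)$ with $W$ closed. By \eqref{eqn:covariance}, $W$ is $G$-invariant. We now regard $\rho$ as a faithful representation of $C_0(W)$. The groupoid $G \ltimes W$ is amenable, so $D = C^*(G \ltimes W,\Sigma)$ is nuclear and satisfies the UCT. Pulling back sections gives a *-homomorphism $\theta : A \to D$.

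For an open bisection $U$ of $G$, the finite sums $d = \sum_i \theta(a_i)F_i$, with $a_i \in C_c(U,\Sigma)$ and $F_i \in C_0(W)$, are dense in the $C_0$-sections over $U \ltimes W$. Set $\tilde\pi_U(d) = \sum_i \pi(a_i)\rho(F_i)$. Since $\tilde\pi_U(d)^*\tilde\pi_U(d) = \rho(d^*d)$, this is well defined and extends by continuity. The maps $\tilde\pi_U$ are compatible with inclusions of bisections, and they respect products and adjoints by \eqref{eqn:covariance}. Using partitions of unity on $G$, they combine to a *-homomorphism on $C_c(G \ltimes W,\Sigma)$. It extends to $\tilde\pi : D \to N$, and $\tilde\pi \circ \theta = \pi$.

Composing $\tilde\pi$ with the trace of $N$ gives a trace $\sigma$ on $D$ with $\sigma \circ \theta = \tau$. The restriction of $\sigma$ to $C_0(W)$ is an invariant probability measure of full support. Together with the canonical expectation, it defines a faithful trace $\sigma_0$ on $D$. For $0 < t < 1$, the faithful trace $(1-t)\sigma + t\sigma_0$ is quasidiagonal by \cite{TWW}. Quasidiagonal traces form a weak$^*$-closed set of traces, so $\sigma$, and hence $\tau$, is quasidiagonal.

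If $\tau$ is faithful, then $\theta$ is injective. The algebra $D$ is separable and nuclear, satisfies the UCT, and has a faithful trace. It therefore embeds into a unital, simple AF-algebra by \cite[Theorem A]{SchAF}, and so does $A$.
\end{proof}

We finish by checking that the hypotheses of Theorems~\ref{thm:crossed} and~\ref{thm:groupoid} do not imply the UCT, even in the presence of a faithful amenable trace.

\begin{example}\label{ex:nonUCT}
Let $\Gamma$ be a torsion-free cocompact lattice in $Sp(n,1)$, where $n \geq 2$. It acts amenably on the sphere at infinity $Z$ of quaternionic hyperbolic space. Let $\nu$ be the rotation-invariant probability measure on $Z$, and let $c$ be the continuous cocycle determined by $\nu(gE) = \int_E c(g,z)\,d\nu(z)$. The action
\[ g(z,t) = (gz,\, t + \log c(g,z)) \]
on $Z \times \mathbb R$ preserves the measure $\mu = \nu \times e^{-t}dt$. Adjoin a fixed point $\infty$ at $t = +\infty$. Put $U = \{t > 0\} \cup \{\infty\}$ and $B = C_0(\Gamma U)$, and let $A$ be the hereditary subalgebra of $B \rtimes_r \Gamma$ generated by $C_0(U)$. Then $A$ is full in $B \rtimes_r \Gamma$, and it is the reduced algebra of a partial action of $\Gamma$ on $U$. So both theorems apply to $A$.

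Since $\Gamma$ is exact, evaluation at $\infty$ gives an extension
\[ 0 \to I \to A \to C^*_r(\Gamma) \to 0, \]
and $I$ is nuclear because the action on $Z$ is amenable. The measure $\mu|_U$ defines a faithful trace $\tau$ on $A$. As $\infty$ is a null point, $\pi_\tau(A)'' = \pi_\tau(I)''$, so $\tau$ is amenable.

Skandalis showed in \cite{Skandalis} that the quotient map
\[ A' \otimes_{\max} C^*_r(\Gamma) \to A' \otimes_{\min} C^*_r(\Gamma) \]
induces an isomorphism in $K$-theory whenever $A'$ is KK-equivalent to a nuclear C$^*$-algebra, and that it does not do so for $A' = C^*_r(\Gamma)$. Both tensor products with $C^*_r(\Gamma)$ preserve the extension above, and they agree on $I$. By the five lemma, the map does not induce an isomorphism for $A' = A$. Thus $A$ is not KK-equivalent to a nuclear C$^*$-algebra, and in particular it does not satisfy the UCT.
\end{example}

\begin{thebibliography}{99}

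\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Exact groupoids}, arXiv:1605.05117.

\bibitem{BarlakLi} S.~Barlak and X.~Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. \textbf{316} (2017), 748--769.

\bibitem{Blackadar} B.~Blackadar, \emph{Operator algebras}, Encyclopaedia Math. Sci. 122, Springer, 2006.

\bibitem{BrownPedersen} L.~G. Brown and G.~K. Pedersen, \emph{C$^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991), 131--149.

\bibitem{Brown} N.~P. Brown, \emph{Invariant means and finite representation theory of C$^*$-algebras}, Mem. Amer. Math. Soc. \textbf{184} (2006), no.~865.

\bibitem{BrownOzawa} N.~P. Brown and N.~Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{ChoiEffros} M.-D. Choi and E.~G. Effros, \emph{The completely positive lifting problem for C$^*$-algebras}, Ann. of Math. \textbf{104} (1976), 585--609.

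\bibitem{EK} G.~A. Elliott and D.~Kucerovsky, \emph{An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. \textbf{198} (2001), 385--409.

\bibitem{GabeAbs} J.~Gabe, \emph{A note on nonunital absorbing extensions}, Pacific J. Math. \textbf{284} (2016), 383--393.

\bibitem{GabeQD} J.~Gabe, \emph{Quasidiagonal traces on exact C$^*$-algebras}, J. Funct. Anal. \textbf{272} (2017), 1104--1120.

\bibitem{Higson} N.~Higson, \emph{Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. \textbf{10} (2000), 563--581.

\bibitem{HuaWhite} S.~Hua and S.~White, \emph{Uniqueness for embeddings of nuclear C$^*$-algebras into type II$_1$ factors}, arXiv:2601.08779.

\bibitem{Lin} H.~Lin, \emph{C$^*$-algebras of essentially tracially rank one}, arXiv:2610.14711.

\bibitem{MeyerNest} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

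\bibitem{Neagu} R.~Neagu, \emph{A note on when amenable traces are quasidiagonal}, arXiv:2211.01666.

\bibitem{Ozawa} N.~Ozawa, \emph{The hyperfinite II$_1$ factor is not quasidiagonal}, arXiv:2609.08892.

\bibitem{Rordam} M.~R{\o}rdam, \emph{Stable C$^*$-algebras}, in Operator algebras and applications, Adv. Stud. Pure Math. 38, Math. Soc. Japan, 2004, 177--199.

\bibitem{Sch} C.~Schafhauser, \emph{A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. \textbf{759} (2020), 291--304; arXiv:1701.02180.

\bibitem{SchAF} C.~Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. \textbf{192} (2020), 309--352.

\bibitem{SimsWilliams} A.~Sims and D.~P. Williams, \emph{Amenability for Fell bundles over groupoids}, Illinois J. Math. \textbf{57} (2013), 429--444.

\bibitem{Skandalis} G.~Skandalis, \emph{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J.~Cuntz)}, $K$-Theory \textbf{1} (1988), 549--573.

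\bibitem{Takeishi} T.~Takeishi, \emph{On nuclearity of C$^*$-algebras of Fell bundles over \'etale groupoids}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 251--268.

\bibitem{TWW} A.~Tikuisis, S.~White, and W.~Winter, \emph{Quasidiagonality of nuclear C$^*$-algebras}, Ann. of Math. \textbf{185} (2017), 229--284.

\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory \textbf{17} (1999), 215--264.

\bibitem{Zimmer} R.~J. Zimmer, \emph{Amenable ergodic group actions and an application to Poisson boundaries of random walks}, J. Funct. Anal. \textbf{27} (1978), 350--372.

\end{thebibliography}

\end{document}
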